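\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mcg}{\mathrm{Mod}}
\newcommand{\pmcg}{\mathrm{PMod}}
\newcommand{\psl}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\conf}{\mathrm{Conf}}
\newcommand{\pml}{\mathcal{PML}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lam}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\title[Irreducible geometric representations]{Irreducible geometric representations of the braid group in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

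\begin{document}

\begin{abstract}
We study homomorphisms from the braid group on $n\ge 5$ strands to mapping class groups, with no bound on the genus of the target. On a nonorientable surface, every irreducible homomorphism sends the commutator subgroup to a finite group. On an orientable surface, every other irreducible homomorphism is the monodromy of a holomorphic family of Riemann surfaces, and there are finitely many of these up to conjugacy. For reducible homomorphisms, the least genus in which a nonorientable piece carries a non-elementary action is of order $n^3$. These results rest on a dichotomy valid for all quasi-projective groups, which also answers a question of Antonakoudis, Aramayona and Souto.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces in this paper are compact and connected, and have negative Euler characteristic. We write $S=S_{g,b}$ for an orientable and $N=N_{g,b}$ for a nonorientable surface of genus $g$ with $b$ boundary components, and $F$ for a surface of either kind. The mapping class group $\mcg(F)$ is formed from all homeomorphisms of $F$, and isotopies may move the boundary. Its subgroup $\pmcg(F)$ preserves each boundary component. For orientable surfaces, a superscript $+$ indicates the orientation preserving subgroup. The braid group $\B_n$ has standard generators $\sigma_1,\dots,\sigma_{n-1}$ and commutator subgroup $\B_n'$.

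Homomorphisms from $\B_n$ to mapping class groups are known as \emph{geometric representations}. They have been classified when the genus is small compared with $n$. For the target $\pmcg^+(S_{g,b})$ this was done by Castel \cite{Castel} for $g\le n/2$, and by Chen and Mukherjea \cite{CM} for $g<n-2$ and large $n$. For the target $\pmcg(N_{g,b})$ it was done by Stukow and Szepietowski \cite{SS} for $n\ge 14$ and $g\le 2\lfloor n/2\rfloor+1$. Our aim is to describe what happens when the genus is arbitrary.

\subsection{Irreducible representations and pieces}
A \emph{multicurve} is a set of isotopy classes of disjoint simple closed curves, one-sided or two-sided, none of which is peripheral or bounds a disc or a M\"obius band. A subgroup of $\mcg(F)$ is \emph{irreducible} if it preserves no nonempty multicurve. It is \emph{non-elementary} if it is irreducible and not virtually cyclic. We apply the same words to a homomorphism with such an image.

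Given $\rho\colon\B_n\to\mcg(F)$, choose a maximal invariant multicurve $\A$. The components of $F$ cut along $\A$ are the \emph{pieces} of $\rho$. The stabiliser $\Gamma_R\le\B_n$ of a piece $R$ has finite index, and the induced homomorphism
\[\rho_R\colon\Gamma_R\to\mcg(R)\]
is irreducible because $\A$ is maximal.

\subsection{Holomorphic representations}
Let $M$ be a smooth connected complex quasi-projective variety with universal cover $\wt M$. An orientation of $S$ determines a complex structure on the Teichm\"uller space $\T(S)$, where boundary components are regarded as punctures. The opposite orientation gives the conjugate structure. We call $\rho\colon\pi_1(M)\to\mcg^+(S)$ \emph{holomorphic} if, for some orientation of $S$, there is a nonconstant $\rho$-equivariant holomorphic map $\wt M\to\T(S)$. This means that $\rho$ is the monodromy of a non-isotrivial holomorphic family of Riemann surfaces over $M$.

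The definition applies to $\B_n$ and its subgroups of finite index, because $\B_n$ is the fundamental group of the variety $\conf_n$ of $n$-element subsets of $\CC$.

\subsection{The main theorems}

\begin{theorem}\label{thm:non}
Let $n\ge 5$ and let $N=N_{g,b}$, with $g$ and $b$ arbitrary. If $\rho\colon\B_n\to\mcg(N)$ is irreducible, then $\rho(\B_n')$ is finite. If $b>0$, every irreducible homomorphism $\B_n\to\pmcg(N)$ has cyclic image.
\end{theorem}

On orientable surfaces, branched coverings of the sphere supply many irreducible representations. In the next theorem $\B_n$ acts on $S_{0,n+1}$ in the usual way. We denote by $\ell$ the translation length in the Teichm\"uller metric, which for a pseudo-Anosov class is the logarithm of the dilatation.

\begin{theorem}\label{thm:or}
Let $n\ge 5$ and let $S$ be any orientable surface. Suppose that $\rho\colon\B_n\to\mcg^+(S)$ is irreducible and $\rho(\B_n')$ is infinite. Then for exactly one orientation of $S$ there is a $\rho$-equivariant holomorphic map $f\colon\T(S_{0,n+1})\to\T(S)$, and $f$ is unique. Moreover:
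\begin{enumerate}
\item for given $n$ and $S$ there are finitely many such $\rho$ up to conjugacy;
\item for every Dehn twist $t\in\B_n$, a positive power of $\rho(t)$ is a product, possibly empty, of commuting Dehn twists of the same handedness as $t$;
\item $\ell(\rho(\beta))\le\ell(\beta)$ for all $\beta\in\B_n$. If equality holds for all pseudo-Anosov $\beta$, then $f$ is given by pulling back complex structures along a branched covering.
\end{enumerate}
\end{theorem}

A piece of a reducible representation is preserved only by a subgroup of $\B_n$, and Theorem \ref{thm:non} can fail for subgroups. We determine, up to a constant factor, the genus in which this first happens.

\begin{theorem}\label{thm:pieces}
Let $n\ge 60$.
\begin{enumerate}
\item Let $R$ be a piece of a homomorphism $\rho\colon\B_n\to\mcg(F)$ whose orbit has fewer than $\binom n3$ elements. Then either $\rho_R$ has virtually cyclic image, or $R$ is orientable and $\rho_R$ is holomorphic.
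\item If $F=N_{g,b}$ and $g<\binom n3$, then $\rho_R$ has virtually cyclic image for every nonorientable piece $R$.
\item The conclusion of (2) fails for $g=5n(n-1)(n-2)$ and $b=0$.
\end{enumerate}
\end{theorem}

All three theorems depend on the following dichotomy.

\begin{theorem}\label{thm:dich}
Let $M$ be a smooth connected quasi-projective variety and let $\rho\colon\pi_1(M)\to\mcg(F)$ be non-elementary. If $F$ is orientable, assume that $\rho$ takes values in $\mcg^+(F)$. Then at least one of the following holds.
\begin{enumerate}
\item $F$ is orientable and $\rho$ is holomorphic.
\item There is a homomorphism $\theta$ from $\pi_1(M)$ onto a non-elementary Fuchsian group such that $\rho(\ker\theta)$ is finite.
\end{enumerate}
\end{theorem}

In case (2) we say that $\rho$ is \emph{fibred}. Here is an application to homomorphisms between mapping class groups.

\begin{theorem}\label{thm:app}
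Let $h\ge 2$ and $r\ge 0$.
\begin{enumerate}
\item Every irreducible homomorphism $\pmcg^+(S_{h,r})\to\mcg(N)$ has finite image.
\item Every irreducible homomorphism $\pmcg^+(S_{h,r})\to\mcg^+(S)$ admits an equivariant holomorphic map $\T(S_{h,r})\to\T(S)$, for a suitable orientation of $S$.
\item For $g\ge 5$, no subgroup of finite index in $\mcg(N_{g,b})$ is the fundamental group of a smooth quasi-projective variety.
\end{enumerate}
\end{theorem}

Part (2) answers a question of Antonakoudis, Aramayona and Souto \cite[Question 1.3]{AAS}, recalled in \cite{DHMS}.

\subsection{Comparison with earlier work}
The proofs in \cite{Castel,CM,SS} count the curves in the canonical reduction systems of the $\rho(\sigma_i)$, and this is where they need a bound on the genus. In genus zero, De Pool, Huxford, Minahan and Schillewaert \cite{DHMS} recently classified the irreducible homomorphisms $\B_n\to\B_m$ for $n\ge5$ and all $m$. It has long been known that holomorphic representations are irreducible \cite{Shiga}, and Theorem \ref{thm:or} is a converse for braid groups. We do not list the holomorphic representations. In particular, we do not decide whether all of them come from branched coverings, which is the kind of answer expected in \cite{CM}.

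Our analytic input is the theorem of Daskalopoulos and Mese \cite{DM} on harmonic maps of finite energy into Teichm\"uller space. Theorem \ref{thm:dich} is modelled on the factorisation theorems of Jost and Yau \cite{JY}, Carlson and Toledo \cite{CT}, and Corlette and Simpson \cite{CS}, whose targets are locally symmetric spaces or linear groups. When the monodromy at infinity obstructs finite energy, we find a fibration from divisors at infinity. This idea was used by Loray, Pereira and Touzet \cite{LPT} for linear representations of rank two, and here pseudo-Anosov laminations take the place of eigenlines. Maps of infinite energy are constructed in the preprint \cite{DM2}, which we do not use. For monodromies already known to be holomorphic, a related finiteness theorem is due to Delzant \cite{Del}.

\subsection{Outline of the paper}
Section \ref{sec:prel} collects background material. Section \ref{sec:plan} reduces Theorem \ref{thm:dich} to three propositions, which are proved in Sections \ref{sec:pA}--\ref{sec:rank}. Section \ref{sec:index} describes the subgroups of $\B_n$ of index less than $\binom n3$. The remaining theorems are deduced in Section \ref{sec:end}.

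\section{Preliminaries}\label{sec:prel}

\subsection{Non-elementary subgroups}\label{ss:nonel}
We use the following facts from \cite{Ivanov,MP}. A subgroup $G\le\mcg^+(S)$ is non-elementary if and only if it contains two pseudo-Anosov classes with disjoint fixed sets in the space $\pml(S)$ of projective measured laminations. Such groups are also called sufficiently large. In this case $G$ contains a nonabelian free group, has no finite orbit in $\pml(S)$, and its subgroups of finite index are non-elementary. A normal subgroup of $G$ which fixes a point of $\pml(S)$ is finite. Indeed, its fixed set is closed and $G$-invariant, so it contains the fixed points of both pseudo-Anosov classes.

Let $S\to N$ be the orientation double cover, with deck involution $\tau$. Orientation preserving lifts give an embedding $\mcg(N)\to\mcg^+(S)$ whose image commutes with $\tau$ \cite{BC,GGM}.

\begin{lemma}\label{lem:lift}
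The lift $\wt G$ of a non-elementary subgroup $G\le\mcg(N)$ is non-elementary.
\end{lemma}
\begin{proof}
The group $\wt G\cong G$ is not virtually cyclic. If it were reducible then, being infinite, it would have a nonempty canonical reduction system \cite[Chapter 7]{Ivanov}. This system is preserved by the normaliser of $\wt G$, hence by $\tau$. Its geodesic representative, for a hyperbolic metric lifted from $N$, projects to a disjoint union of simple closed geodesics. These form a $G$-invariant multicurve, a contradiction.
\end{proof}

\subsection{Laminations of pseudo-Anosov components}
Let $\mcg_3\le\mcg^+(S)$ be the subgroup acting trivially on $H_1(S;\Z/3)$ and on the set of boundary components. It is torsion-free. Its elements preserving a multicurve also preserve each curve of it and each complementary component, and the group induced on such a component is torsion-free \cite[Chapter 1]{Ivanov}.

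For $f\in\mcg^+(S)$, let $\Lam(f)\subset\pml(S)$ consist of the attracting and repelling laminations of the pseudo-Anosov components of a positive power of $f$ lying in $\mcg_3$. Thus $\Lam(f)$ is empty if and only if $f$ is a root of a (possibly trivial) multitwist. For a subgroup $A$ put $\Lam(A)=\bigcup_{f\in A}\Lam(f)$. If $A$ is abelian, then $\Lam(A)$ is finite, and if also $A\le\mcg_3$, then $A$ fixes each element of $\Lam(A)$ \cite{BLM,Ivanov}.

\begin{lemma}\label{lem:lam}
Let $\lambda\in\Lam(f)$ and let $G_\lambda$ be the stabiliser of $\lambda$ in $\mcg_3$.
\begin{enumerate}
\item There is a homomorphism $\chi\colon G_\lambda\to\Z$ such that $\chi(g)\ne0$ if and only if $\lambda\in\Lam(g)$.
\item $G_\lambda$ is closed in the profinite topology of $\mcg^+(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the subsurface filled by $\lambda$. The stabiliser of $\lambda$ in $\mcg(Y)$ is virtually cyclic, so the torsion-free group induced by $G_\lambda$ on $Y$ is generated by one pseudo-Anosov class. This gives $\chi$.

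Let $f_Y\in\mcg^+(S)$ be supported in $Y$ and induce this generator. An element of $\mcg_3$ commuting with $f_Y$ fixes $\lambda$. Conversely, $G_\lambda$ commutes with $f_Y$. Indeed, the preimage of our cyclic group in the mapping class group of $Y$ relative to $\partial Y$ is a central extension of $\Z$, hence abelian. So $G_\lambda$ is the intersection of $\mcg_3$ with a centraliser. Centralisers are closed, because $\mcg^+(S)$ is residually finite \cite{FM}.
\end{proof}

\subsection{Teichm\"uller space}
We give $\T=\T(S)$ the Weil--Petersson metric; see \cite{Wol}. It is a real-analytic K\"ahler metric of negative sectional curvature. At each point the exponential map is a diffeomorphism from a star-shaped domain onto $\T$. The completion $\ov\T$ is a CAT(0) space, with strata indexed by multicurves. The metric is bounded above by a multiple of the Teichm\"uller metric, which equals the Kobayashi metric by Royden's theorem. The group $\mcg(S)$ acts on $\T$ properly discontinuously by isometries, and orientation reversing classes act antiholomorphically.

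A smooth map $u$ from a complex manifold to $\T$ is \emph{pluriharmonic} if its restriction to every holomorphic disc is harmonic. Such a map is real-analytic.

\begin{theorem}[Daskalopoulos--Mese \cite{DM}]\label{thm:DM}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group, and let $\rho\colon\pi_1(M)\to\mcg^+(S)$ be non-elementary. If there is a $\rho$-equivariant map $\wt M\to\ov\T$ of finite energy, then there is a $\rho$-equivariant pluriharmonic map $\wt M\to\T$.
\end{theorem}

Here a harmonic map to $\ov\T$ exists by the properness theorem of \cite{DW}. The main theorem of \cite{DM} says that it is a pluriharmonic map into a single stratum. That stratum is $\rho$-invariant, so it is $\T$.

The next lemma is a variant of the rigidity theorem of \cite{IS}.

\begin{lemma}\label{lem:unique}
Let $M$ be a smooth connected quasi-projective variety, and let $u,u'\colon\wt M\to\T$ be equivariant for the same homomorphism. Suppose that each is holomorphic or antiholomorphic, and that $u$ is nonconstant. Then $u=u'$.
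\end{lemma}
\begin{proof}
The function $\delta=d(u,u')^2$ descends to $M$. Any tangent vector of $M$ is tangent to a smooth, locally closed algebraic curve $C\subset M$, which we make hyperbolic by deleting points. On $C$ both maps are harmonic, and $d^2$ is convex, so $\delta$ is subharmonic. By the Schwarz lemma both maps are Lipschitz for the hyperbolic metric of $C$. In a coordinate $t$ at a puncture this gives $\delta=O((\log\log|t|^{-1})^2)=o(\log|t|^{-1})$. Hence $\delta$ extends subharmonically to the compactification of $C$, and is constant.

Suppose that this constant is positive. As $\Delta\delta=0$ and the curvature is negative, the second variation formula shows that $du(TC)$ is tangent to the geodesic from $u$ to $u'$. But $du(TC)$ is a complex subspace, so it is zero. Thus $du$ vanishes on the open set $\{u\ne u'\}$, which must therefore be empty.
\end{proof}

\subsection{Quasi-projective varieties}
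By a \emph{compactification} of $M$ we mean a smooth projective variety $\ov M$ such that $D=\ov M\setminus M$ is a divisor with simple normal crossings. A \emph{meridian} is a small loop around a component of $D$. The \emph{local group} $A_x$ of $x\in\ov M$ is the image of $\pi_1(U_x\setminus D)$ in $\pi_1(M)$, where $U_x$ is a small polydisc around $x$. It is abelian and is generated by the meridians of the branches of $D$ at $x$. There are finitely many local groups up to conjugacy.

If $\varphi\colon M\to C$ is a surjective morphism onto a smooth curve, with connected general fibre $\Phi$, then there is an exact sequence
\begin{equation}\label{eq:orb}
\pi_1(\Phi)\to\pi_1(M)\to\pi_1^{\mathrm{orb}}(C)\to1,
\end{equation}
where the orbifold structure records the multiple fibres \cite{CKO}. We will obtain such morphisms from the following result.

\begin{theorem}[Totaro {\cite[Theorem 2.1]{Tot}}]\label{thm:Tot}
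Let $Z_1,Z_2,Z_3$ be pairwise disjoint, nonzero, connected effective divisors on a smooth complex projective variety, with proportional rational cohomology classes. Then there is a morphism with connected fibres onto a smooth curve such that each $Z_i$ is a rational multiple of a fibre.
\end{theorem}

\section{Proof of Theorem \ref{thm:dich}}\label{sec:plan}

In Sections \ref{sec:pA}--\ref{sec:rank} we fix a compactification $\ov M$, put $\Gamma=\pi_1(M)$, and assume that $\rho\colon\Gamma\to\mcg^+(S)$ is non-elementary. For a map $u\colon\wt M\to\T$, we denote by $\partial u$ the restriction of the complexified differential to vectors of type $(1,0)$. It takes values in $T\T\otimes\CC$. We prove three statements.
\begin{enumerate}
\item If the image of some meridian has a pseudo-Anosov component, then $\rho$ is fibred (Proposition \ref{prop:pA}).
\item Otherwise, either $\rho$ is holomorphic, or there is an equivariant pluriharmonic map $u$ such that $\partial u$ has rank at most one everywhere (Proposition \ref{prop:harm}).
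\item In the last case $\rho$ is fibred (Proposition \ref{prop:rank}).
\end{enumerate}
Together they give Theorem \ref{thm:dich} for orientable surfaces.

Now let $F=N$. By Lemma \ref{lem:lift}, the lift $\wt\rho$ of $\rho$ to the double cover is non-elementary. Suppose that it admits a nonconstant equivariant holomorphic map $u$. The involution $\tau$ commutes with the image of $\wt\rho$, so $\tau\circ u$ is equivariant and antiholomorphic. Lemma \ref{lem:unique} gives $u=\tau\circ u$, which forces $u$ to be constant. This contradiction shows that $\wt\rho$ is fibred. Since lifting is injective, $\rho$ is fibred too. \qed

\section{Meridians with a pseudo-Anosov component}\label{sec:pA}

\begin{prop}\label{prop:pA}
If $\Lam(\rho(\mu))\ne\emptyset$ for some meridian $\mu$, then $\rho$ is fibred.
\end{prop}
\begin{proof}
If $\dim M=1$, then $\Gamma$ is itself a non-elementary Fuchsian group. If $\dim M>2$, a general complete intersection surface has the same fundamental group \cite{GM} and meets each component of $D$ transversally. So we may assume that $\dim M=2$. Fix $\lambda\in\Lam(\rho(\mu))$.

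\medskip
\noindent{\bf Step 1: a divisor along which $\lambda$ is invariant.}
The sets $\Lam(\rho(A_x))$ are finite, and there are finitely many of them up to translation. By Lemma \ref{lem:lam}(2) there is a normal subgroup $H$ of finite index in $\mcg^+(S)$, contained in $\mcg_3$, such that each $H$-orbit meets each of these sets at most once. Let $M_0\to M$ be the finite cover with fundamental group $\Gamma_0=\rho^{-1}(H)$. Choose a compactification $\ov M_0$ which maps to $\ov M$, and let $D_0$ be its boundary. From now on $A_x$ denotes a local group of $\ov M_0$. Each such group is contained in a local group of $\ov M$.

Consider the locally constant sheaf of sets on $M_0$ defined by the orbit $\mathcal O=\rho(\Gamma_0)\lambda$. For $x\in D_0$, the set $\mathcal O\cap\Lam(\rho(A_x))$ has at most one element. Let $E$ be the set of those $x$ for which it has one. This element is fixed by $\rho(A_x)$, so it defines a section of the sheaf over $U_x\setminus D_0$.

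Membership of $E$ is locally constant along the smooth part of $D_0$. By Lemma \ref{lem:lam}(1), a node belongs to $E$ if and only if at least one of its two branches does. Hence $E$ is a union of components of $D_0$. It is nonempty, since a power of $\mu$ is a meridian of $D_0$. Replace $E$ by one of its connected components, and call its irreducible components $E_i$.

By uniqueness, the local sections along $E$ are compatible. They give a section over $V\setminus D_0$, where $V$ is a regular neighbourhood of $E$. Thus, for a suitable path to the base point, $\rho(\pi_1(V\setminus D_0))\le G_\lambda$, and we get a class
\[\chi\circ\rho\in H^1(V\setminus D_0;\Z).\]
Its value $a_i$ on the meridian of $E_i$ is nonzero. It vanishes on the meridians of the other branches of $D_0$ meeting $V$, since these are not in $E$. Put $Z=\sum a_iE_i$. By the exact sequence
\[H^1(V\setminus D_0)\to H^2(V,V\setminus D_0)\to H^2(V),\]
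the class of $Z$ vanishes on $V$. Therefore
\begin{equation}\label{eq:Z}
Z\cdot E_i=0\quad\text{for all }i.
\end{equation}

\medskip
\noindent{\bf Step 2: a fibration of a finite cover.}
The stabiliser of $\lambda$ in $\Gamma_0$ is closed in the profinite topology, and has infinite index because $\rho$ is non-elementary. Hence there is a finite cover $M_1\to M_0$, Galois over $M$, in which the preimage of $V\setminus D_0$ has at least three components. Extend it to a morphism of compactifications $q\colon\ov M_1\to\ov M_0$. Then $q^{-1}(V)$ also has at least three components, and each maps properly onto $V$.

Write $Z=Z_+-Z_-$, with $Z_\pm$ effective and without common components. If both are nonzero, then \eqref{eq:Z} and the connectedness of $E$ give $Z_+^2=Z_+\cdot Z_->0$. The parts of $q^*Z_+$ in two components of $q^{-1}(V)$ are then disjoint divisors of positive square. This contradicts the Hodge index theorem. So, up to sign, $Z$ is effective with support $E$.

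Let $Z_1,Z_2,Z_3$ be the parts of $q^*Z$ supported on three different connected components of $q^{-1}(E)$. They are disjoint, and $Z_j^2=q_*Z_j\cdot Z=0$ by \eqref{eq:Z}. By the Hodge index theorem their classes are proportional. Theorem \ref{thm:Tot} gives a morphism $\varphi\colon\ov M_1\to C$ with connected fibres, one of which is supported on $Z_1$.

Let $\Phi$ be a general fibre of $\varphi|_{M_1}$. The fibres close to $Z_1$ lie in $q^{-1}(V)$, so $\rho(\pi_1(\Phi))$ fixes a translate of $\lambda$. By \eqref{eq:orb} this group is normal in the non-elementary group $\rho(\pi_1(M_1))$. It is therefore finite by Section \ref{ss:nonel}, and trivial because $\mcg_3$ is torsion-free.

\medskip
\noindent{\bf Step 3: descent to $M$.}
Let $G$ be the deck group of $M_1\to M$, and let $g\in G$. The group $\pi_1(g\Phi)$ is also killed by $\rho$. If $\varphi$ were nonconstant on $g\Phi$, this group would map onto a subgroup of finite index in the orbifold group in \eqref{eq:orb}, and $\rho$ would have finite image. So $G$ permutes the general fibres of $\varphi$ and acts on $C$.

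We obtain a morphism $M\to C/G$ whose general fibre is connected and finitely covered by $\Phi$. Apply \eqref{eq:orb} to this morphism onto its image. It gives a surjection $\theta$ from $\Gamma$ to the group of an orientable $2$-orbifold, with $\rho(\ker\theta)$ finite. As $\rho(\Gamma)$ contains a nonabelian free group, so does the orbifold group. Hence it is a non-elementary Fuchsian group.
\end{proof}

\section{Meridians mapped to roots of multitwists}\label{sec:harm}

\begin{prop}\label{prop:harm}
Suppose that $\rho(\mu)$ is a root of a multitwist for every meridian $\mu$. Then there is a nonconstant equivariant pluriharmonic map $u\colon\wt M\to\T$. Either $u$ is holomorphic or antiholomorphic, or $\partial u$ has rank at most one everywhere.
\end{prop}
\begin{proof}
For each $x\in\ov M$, a subgroup of finite index in $\rho(A_x)$ consists of multitwists about one multicurve. This subgroup fixes the corresponding stratum of $\ov\T$ pointwise. So $\rho(A_x)$ has a finite orbit in the complete CAT(0) space $\ov\T$, and hence a fixed point.

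Cover $\ov M$ by finitely many polydiscs $U_a$ of the form $U_x$, and choose a subordinate smooth partition of unity $(\psi_a)$. The fixed points provide locally constant equivariant maps $s_a$ from the preimage of $U_a\setminus D$ in $\wt M$ to $\ov\T$. Define $u_0(y)$ to be the barycentre of the points $s_a(y)$ with weights $\psi_a(y)$. This is an equivariant map $\wt M\to\ov\T$.

The function $d(s_a,s_b)$ descends to a locally constant function on $(U_a\cap U_b)\setminus D$. As $D$ does not separate locally, it extends across $D$, and so it is bounded on the intersection of the supports of $\psi_a$ and $\psi_b$. The barycentre is $1$-Lipschitz for the Wasserstein distance \cite{Sturm}. It follows that $u_0$ has bounded energy density for any smooth metric on $\ov M$. A K\"ahler metric of Poincar\'e type on $M$ is complete, has finite volume, and dominates such a smooth metric \cite{CG}. For this metric $u_0$ has finite energy, and Theorem \ref{thm:DM} gives $u$. It is nonconstant because $\rho(\Gamma)$ is infinite.

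The rest is Siu's argument \cite{Siu}. In holomorphic coordinates, pluriharmonicity reads $\nabla_{\bar\imath}u_k=0$. Hence the curvature tensor satisfies $\mathrm{Rm}(u_{\bar\imath},u_{\bar\jmath})u_k=0$, and
\[\mathrm{Rm}(X,Y,\ov X,\ov Y)=0\quad\text{for all $X,Y$ in the image of $\partial u$ at a point.}\]
The Weil--Petersson curvature is strongly negative in the sense of Siu \cite{Sch,DM}. So this equation implies
\[X^{1,0}\otimes Y^{0,1}=Y^{1,0}\otimes X^{0,1}.\]
If the two sides are nonzero, then $X$ and $Y$ are proportional. Thus, if $X$ and $Y$ are independent, both sides vanish, and $X,Y$ are both of type $(1,0)$ or both of type $(0,1)$. Consequently $u$ is holomorphic or antiholomorphic near any point where $\partial u$ has rank at least two. By analyticity it is then so everywhere.
\end{proof}

\section{Pluriharmonic maps of rank one}\label{sec:rank}

Throughout this section $u\colon\wt M\to\T$ is an equivariant pluriharmonic map such that $\partial u$ has rank at most one everywhere.

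\begin{prop}\label{prop:rank}
If such a map exists, then $\rho$ is fibred.
\end{prop}

The vectors $u_{\bar\imath}$ are pairwise dependent, so the curvature of $u^*T\T\otimes\CC$ has no part of type $(0,2)$. By the Koszul--Malgrange theorem this bundle is holomorphic, and pluriharmonicity says that $\partial u$ is a holomorphic $1$-form with values in it. Its zero set is a proper analytic subset of $\wt M$. Let $U$ be the complement, which is connected and $\Gamma$-invariant.

On $U$ the kernel of $\partial u$ is a holomorphic field of hyperplanes. It is integrable, because the vector fields annihilated by $du$ are closed under brackets. The map $u$ is constant on the leaves. So locally on $U$ we have
\begin{equation}\label{eq:chart}
u=v\circ z,
\end{equation}
where $z$ is a holomorphic submersion onto a disc $W\subset\CC$, and $v\colon W\to\T$ is harmonic with $v_z$ nowhere zero. We call such a map $v$ a \emph{chart}.

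\begin{lemma}\label{lem:imm}
Every chart is an immersion on a dense open set.
\end{lemma}
\begin{proof}
Otherwise, by analyticity, some chart has real rank one everywhere. Locally $v=c\circ s$, where $c$ is a curve of unit speed and $s$ is a real submersion. Harmonicity gives
\[s_{z\bar z}\,c'+|s_z|^2\,\nabla_{c'}c'=0.\]
The two terms are orthogonal, so $c$ is a geodesic. In exponential coordinates centred on $c$, the maximal geodesic containing $c$ is cut out by linear equations. By analyticity it contains $u(\wt M)$. Thus $\rho(\Gamma)$ acts properly discontinuously and isometrically on an interval, and is virtually cyclic. This is a contradiction.
\end{proof}

Let $v\colon W\to\T$ and $v'\colon W'\to\T$ be charts. An \emph{equivalence} from $(v,w)$ to $(v',w')$ is a germ of a biholomorphism $\phi$ with $\phi(w)=w'$ and $v'\circ\phi=v$. Let $\Sigma$ be the set of equivalence classes of pairs $(v,w)$.

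\begin{lemma}\label{lem:Sigma}
The set $\Sigma$ is a Hausdorff Riemann surface in such a way that the natural maps $W\to\Sigma$ are holomorphic and open.
\end{lemma}
\begin{proof}
Let $\phi_k$ be equivalences from $(v,w_k)$ to $(v',w_k')$, where $w_k\to w\in W$ and $w_k'\to w'\in W'$. We claim that infinitely many $\phi_k$ are germs of a single map, which represents an equivalence from $(v,w)$ to $(v',w')$.

Give $W$ the real-analytic metric $|v_z|^2|dz|^2$, and similarly $W'$. Equivalences are isometries, so near $w_k$ we have
\[\phi_k=\exp_{w_k'}\circ\, d\phi_k\circ\exp_{w_k}^{-1}.\]
For large $k$, the right side is defined on a fixed ball around $w$. By analyticity it is a holomorphic isometry there and satisfies $v'\circ\phi_k=v$. A subsequence of the differentials converges, so a subsequence of these extensions converges to an equivalence $\phi$ from $(v,w)$ to $(v',w')$. On a smaller ball $\phi^{-1}\phi_k$ tends to the identity and preserves $v$. By Lemma \ref{lem:imm}, $v$ is injective near some point of this ball. Hence $\phi_k=\phi$ for large $k$ in the subsequence, and the claim follows.

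The claim has three consequences. The group $G_w$ of self-equivalences of $(v,w)$ is finite. Two points of a small ball $O$ around $w$ are equivalent only if they lie in one $G_w$-orbit. Finally, inequivalent points have neighbourhoods with disjoint images in $\Sigma$. The discs $O/G_w$ therefore form the required atlas.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Equation \eqref{eq:chart} defines a holomorphic surjection $p\colon U\to\Sigma$, so $\Sigma$ is connected. The group $\rho(\Gamma)$ acts holomorphically on $\Sigma$ by $g[v,w]=[g\circ v,w]$, and $p$ is equivariant. The action is properly discontinuous, since $[v,w]\mapsto v(w)$ is a continuous equivariant map to $\T$. As $\rho(\Gamma)$ contains a nonabelian free group, $\Sigma$ is hyperbolic. Let $\ov\Sigma$ be obtained from $\Sigma$ by filling in all cusps. The action extends to $\ov\Sigma$.

The space $\wt M$ is simply connected, so $\pi_1(U)$ is normally generated by small loops around the hypersurfaces in $\wt M\setminus U$. Each of these loops lies in a punctured holomorphic disc in $U$. By the Schwarz lemma, its image in $\Sigma$ is freely homotopic to arbitrarily short loops. It is thus trivial or winds around a cusp, and in both cases it is trivial in $\ov\Sigma$. Hence $p$ lifts to an open map $\wt p$ from $U$ to the universal cover $\wt\Sigma$ of $\ov\Sigma$.

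For $\gamma\in\Gamma$, the action of $\rho(\gamma)$ on $\ov\Sigma$ has a unique lift $\theta(\gamma)$ to $\wt\Sigma$ with $\wt p\circ\gamma=\theta(\gamma)\circ\wt p$. This defines a homomorphism $\theta\colon\Gamma\to\mathrm{Aut}(\wt\Sigma)$. The group $\rho(\ker\theta)$ acts trivially on $\Sigma$, so it is finite. It follows that $\theta(\Gamma)$ contains a nonabelian free group, and so $\wt\Sigma\ne\CC$. If $\wt\Sigma$ were the sphere, $\Sigma$ would be a hyperbolic surface of finite type, whose automorphism group is finite. Hence $\wt\Sigma$ is the disc and $\theta(\Gamma)\le\psl$. This subgroup is discrete, since it acts properly discontinuously on the preimage of $\Sigma$.
\end{proof}

\section{Subgroups of small index}\label{sec:index}

We begin with the groups that have no fibred representations for an elementary reason.

\begin{lemma}\label{lem:psl}
Every homomorphism to $\psl$
\begin{enumerate}
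\item from $\B_n$, $n\ge5$, has cyclic image;
\item from $\B_m'$, $m\ge7$, is trivial;
\item from $\pmcg^+(S_{h,r})$, $h\ge2$, has cyclic image.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\sigma_1$ is killed, so is $\B_n$. Otherwise the image of $\sigma_1$ has abelian centraliser. The images of $\sigma_3$ and $\sigma_4$ then commute, and the braid relation makes them equal. All pairs $(\sigma_i,\sigma_{i+1})$ are conjugate, so all generators have the same image.

(2) The elements $\sigma_i\sigma_{m-1}^{-1}$, $i\le m-3$, satisfy the relations of $\B_{m-2}$. By (1), $\sigma_1\sigma_2^{-1}$ is killed. Its conjugates in $\B_m$ generate $\B_m'$. They are all conjugate to it in $\B_m'$, because it commutes with $\sigma_4$.

(3) Two curves meeting once extend to a chain of four curves, so by (1) their twists have the same image. Any two nonseparating curves are joined by a sequence of such pairs, and their twists generate the group \cite[Chapter 4]{FM}.
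\end{proof}

For the rest of this section let $n\ge60$ and $m=n-2$. Let $Q\le\B_n$ consist of the braids whose permutation fixes $n-1$ and $n$. Let $K$ be the normal closure of $\B_m'$ in $Q$.

\begin{prop}\label{prop:index}
Every subgroup of index less than $\binom n3$ in $\B_n$ contains a conjugate of $K$. The group $Q/K$ is abelian.
\end{prop}

Let $\Y$ be the set of cosets of such a subgroup, so that $|\Y|<\binom n3$. We view $\B_n$ as the mapping class group of a disc with $n$ punctures. A subdisc $\Delta$ determines a braid subgroup $\B(\Delta)$. It is generated by the half twists about the edges of any embedded tree in $\Delta$ whose vertices are the punctures of $\Delta$. For $y\in\Y$ we say that $\Delta$ is \emph{$y$-cyclic} if $\B(\Delta)'$ fixes $y$.

\begin{lemma}\label{lem:union}
Suppose that $\Delta_1,\Delta_2$ are $y$-cyclic, and that $\B(\Delta_1)$ and $\B(\Delta_2)$ share a half twist $\sigma$ and generate $\B(\Delta)$. Then $\Delta$ is $y$-cyclic.
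\end{lemma}
\begin{proof}
We have $\B(\Delta_i)=\langle\sigma\rangle\B(\Delta_i)'$. So both groups preserve the set $\langle\sigma\rangle y$ and act on it by powers of $\sigma$. The same is then true of $\B(\Delta)$.
\end{proof}

\begin{lemma}\label{lem:six}
For some $y\in\Y$ there is a $y$-cyclic disc with six punctures.
\end{lemma}
\begin{proof}
Take $s=\lfloor n/6\rfloor\ge10$ disjoint discs with six punctures. The commutator subgroups $H_1,\dots,H_s$ of their braid groups commute pairwise and are perfect \cite{GL}. Suppose that none has a fixed point in $\Y$. Let $O$ be an orbit of their product. Renumber so that $H_1,\dots,H_a$ is a minimal subfamily whose product is transitive on $O$.

For $j\le a$, the group $H_j$ permutes the orbits of $H_1\cdots H_{j-1}$ in $O$. If it fixed one of them, by normality it would fix all, contrary to minimality. A nontrivial orbit of a perfect group has at least five points. Hence $|O|\ge5^a$.

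The other $s-a$ groups centralise a transitive group, so their images generate a group acting freely on $O$. Each image is nontrivial and perfect, so its quotient by its centre has order at least $60$. Hence $|O|\ge60^{s-a}$.

Since $5^{0.7}>3$ and $60^{0.3}>3$, these bounds give $|O|\ge3^s$. But $3^s\ge\binom{6s+5}3\ge\binom n3$ for $s\ge10$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:big}
The set $\Y_0$ of fixed points of $\B_m'$ in $\Y$ is nonempty.
\end{lemma}
\begin{proof}
Let $k\ge6$ be the largest number of punctures in a disc which is $y$-cyclic for some $y$. Place the punctures on a circle. For a set $I$ of punctures, let $\Delta_I$ be a thin neighbourhood of its convex hull. All discs with $k$ punctures lie in one $\B_n$-orbit. So for each $I$ with $|I|=k$ we can choose $y_I$ such that $\Delta_I$ is $y_I$-cyclic.

If $I\ne J$ and $|I\cap J|\ge2$, then $y_I\ne y_J$. Indeed, the two discs share a chord, and the chords issuing from a common vertex form a spanning tree of $\Delta_{I\cup J}$. If $y_I=y_J$, Lemma \ref{lem:union} would contradict the maximality of $k$.

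If $k\le n-4$, the sets containing two given punctures yield
\[|\Y|\ge\binom{n-2}{k-2}\ge\binom{n-2}4\ge\binom n3.\]
If $k=n-3$, any two of the sets $I$ share two punctures, and again $|\Y|\ge\binom n3$. Hence $k\ge m$.
\end{proof}

Now place the punctures at $1,\dots,n$ on the real axis.

\begin{lemma}\label{lem:glue}
Let $k\in\{12,13\}$. If the round discs containing $\{1,\dots,k\}$ and $\{k+1,\dots,m\}$ are both $y$-cyclic, then $y\in\Y_0$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\dots,m\}$, with complement $I^c$, let $\Delta_I^+$ and $\Delta_I^-$ be thin neighbourhoods of the hyperbolic convex hulls of $I$ in the upper and lower half-planes. If $|I|=k$, some $\beta_I\in\B_m$ carries the two round discs to $\Delta_I^+$ and $\Delta_{I^c}^-$. These two discs are then $\beta_Iy$-cyclic.

Fix $T\subset\{m-2,m-1,m\}$ with $|T|=k-10$, and put $s=\lfloor(m-3)/2\rfloor\ge27$. Consider the sets $I$ which are the union of $T$ and five of the pairs $\{2i-1,2i\}$, $1\le i\le s$. Their number is
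\[\binom s5\ge\binom{2s+6}3\ge\binom n3>|\Y|.\]
So two different ones, $I$ and $J$, satisfy $\beta_Iy=\beta_Jy=:y'$. As in the previous proof, $\Delta^+_{I\cup J}$ is $y'$-cyclic.

Choose a pair $\{2i-1,2i\}\subset J\setminus I$. The half twist $\sigma_{2i-1}$ belongs to both $\B(\Delta^+_{I\cup J})$ and $\B(\Delta^-_{I^c})$. Join $2i$ to the other points of $I\cup J$ by upper semicircles, and to the points of $(I\cup J)^c$ by lower semicircles. This is an embedded spanning tree, so the two groups generate $\B_m$. By Lemma \ref{lem:union}, $y'\in\Y_0$. Since $\Y_0$ is $\B_m$-invariant, $y\in\Y_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
Let $A_{ij}=(\sigma_{j-1}\cdots\sigma_{i+1})\sigma_i^2(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}$ be the standard pure braids. The group $Q$ is generated by $\B_m$, by $A_{n-1,n}$, and by the $A_{ij}$ with $i\le m<j$. The first two normalise $\B_m'$, so they preserve $\Y_0$.

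Fix $j>m$ and put $z_k=A_{1j}A_{2j}\cdots A_{kj}$. This braid commutes with $\sigma_i$ for all $i<m$ other than $k$. So if $y\in\Y_0$ and $k\in\{12,13\}$, then $z_ky$ satisfies the hypothesis of Lemma \ref{lem:glue}. Thus $z_{12}$ and $z_{13}$ preserve the finite set $\Y_0$, and so does $z_{12}^{-1}z_{13}=A_{13,j}$. The $A_{ij}$ with $i\le m$ are conjugate under $\B_m$. Hence $Q$ preserves $\Y_0$, and $K$ fixes it pointwise. By Lemma \ref{lem:big}, $K$ lies in the stabiliser of a coset.

In $Q/K$ the generators of $\B_m$ have a common image. It is central, because each of the listed generators of $Q$ commutes with one of them. So the image $a_j$ of $A_{ij}$ does not depend on $i\le m$. The elements $a_{n-1}$ and $a_n$ commute, because $A_{2,n-1}$ and $A_{1,n}$ do. The product $A_{m,n-1}A_{m,n}A_{n-1,n}$ is the full twist on three strands and commutes with its factors. Therefore the image of $A_{n-1,n}$ commutes with $a_{n-1}$ and $a_n$.
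\end{proof}

\section{Proofs of Theorems \ref{thm:non}, \ref{thm:or}, \ref{thm:pieces} and \ref{thm:app}}\label{sec:end}

An infinite virtually cyclic group maps with finite kernel onto $\Z$ or onto the infinite dihedral group, and both embed in $\psl$. By Lemma \ref{lem:psl}, a homomorphism from $\B_n$, $n\ge5$, or from $\pmcg^+(S_{h,r})$, $h\ge2$, with virtually cyclic image therefore sends the commutator subgroup to a finite group. By the same lemma these groups have no fibred representations.

\begin{proof}[Proof of Theorem \ref{thm:non}]
By Theorem \ref{thm:dich} for $M=\conf_n$, the homomorphism $\rho$ cannot be non-elementary. So its image is virtually cyclic, and $\rho(\B_n')$ is finite.

Suppose that $b>0$ and the target is $\pmcg(N)$. The perfect group $\rho(\B_n')$ preserves the orientation of each boundary component. A finite group with this property is cyclic \cite[Lemma 5.1]{SS}, so $\rho(\B_n')$ is trivial.
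\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:or}]
The homomorphism $\rho$ is non-elementary and not fibred, so it is holomorphic. By Lemma \ref{lem:unique}, the orientation and the equivariant map $u$ are unique. The universal cover of $\conf_n$ is $\T(S_{0,n+1})\times\CC^2$, where $\CC^2$ covers the affine group of $\CC$. Since $\T(S)$ is a bounded domain, $u$ is constant along $\CC^2$. This gives $f$.

(1) Regard $\conf_n$ as the space of monic polynomials with simple roots, and fix its intersection $C$ with a general line. By Zariski's theorem $\pi_1(C)$ surjects onto $\B_n$. So $\rho$ is determined up to conjugacy by a non-isotrivial holomorphic family over $C$ whose fibres have a given finite type. There are finitely many such families \cite{IS}.

(2) Shrinking the points inside a round disc by a factor $w\to0$ defines a punctured holomorphic disc in $\conf_n$, whose monodromy is the twist about the boundary of that disc. Every Dehn twist in $\B_n$ is conjugate to such a twist or its inverse. So $\rho(t)^{\pm1}$ is conjugate to the monodromy of a holomorphic family over a punctured disc. The assertion follows from stable reduction and the Picard--Lefschetz formula.

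(3) By Royden's theorem $f$ is $1$-Lipschitz for the Teichm\"uller metrics, which gives the inequality. Suppose that equality holds for a pseudo-Anosov $\beta$, and let $x$ lie on its axis. For $k\ge1$, Teichm\"uller distances satisfy
\[d(f(x),f(\beta^kx))\ge k\,\ell(\rho(\beta))=d(x,\beta^kx).\]
So $f$ is isometric on the axis. The image of $\B_n$ has finite index in $\mcg(S_{0,n+1})$, and closed orbits of the Teichm\"uller flow are dense. Hence every geodesic segment is a limit of segments of axes of braids. If equality always holds, $f$ is thus an isometric embedding. By \cite[Theorem 1.1]{BS}, a holomorphic isometric embedding of $\T(S_{h,r})$ with $2h+r\ge5$ is a covering construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pieces}]
(1) Suppose that $\rho_R$ is non-elementary. By Proposition \ref{prop:index}, after replacing $R$ by a translate we have $K\le\Gamma_R$. Let $\Gamma^+\le\Gamma_R$ be the orientation preserving subgroup if $R$ is orientable, and put $\Gamma^+=\Gamma_R$ otherwise. As $K$ is generated by perfect groups, $K\le\Gamma^+$.

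By Lemma \ref{lem:psl}(2), every homomorphism $\Gamma^+\to\psl$ kills $K$. It then has abelian image on $\Gamma^+\cap Q$, which has finite index in $\Gamma^+$. So $\rho_R|_{\Gamma^+}$ is not fibred. By Theorem \ref{thm:dich}, $R$ is orientable and there is a nonconstant $\Gamma^+$-equivariant holomorphic map $u$. For $\gamma\in\Gamma_R\setminus\Gamma^+$ the map $\rho_R(\gamma)^{-1}\circ u\circ\gamma$ would be $\Gamma^+$-equivariant and antiholomorphic, contrary to Lemma \ref{lem:unique}. Hence $\Gamma^+=\Gamma_R$.

(2) The surface $N_{g,b}$ contains at most $g$ disjoint M\"obius bands. So there are at most $g$ nonorientable pieces, and (1) applies.

(3) For a configuration $\{x_1,\dots,x_n\}$ put
\[\varepsilon=\frac{\min_{i\ne j}|x_i-x_j|}{10\max_{i,j}|x_i-x_j|},\qquad
p_{ijk}=x_i+\varepsilon(x_j-x_i)+\varepsilon^2(x_k-x_i),\]
where $i,j,k$ are distinct. These $e=n(n-1)(n-2)$ points are distinct, as one sees by looking at the first index in which two triples differ. We obtain a continuous map $\conf_n\to\conf_e$, and a homomorphism $\kappa\colon\B_n\to\B_e$ which lifts the action of $\B_n$ on ordered triples.

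Glue $e$ copies of $R=N_{5,1}$ to a sphere with $e$ holes, obtaining $N_{5e,0}$. Let $P$ be the mapping class group of $R$ relative to its boundary. Moving the holes by translations, as in \cite{BT}, defines a homomorphism
\[P^e\rtimes\B_e\to\mcg(N_{5e,0}).\]
Let $\Gamma\le\B_n$ be the stabiliser of the triple $(1,2,3)$. Forgetting the other strands maps $\Gamma$ onto the pure braid group on three strands, and hence onto a free group of rank two. The group $\mcg(R)$ is non-elementary (see the end of the next proof), so it has a non-elementary subgroup with two generators. Thus there is $\psi\colon\Gamma\to P$ whose image in $\mcg(R)$ is non-elementary.

Inducing $\psi$ to $\B_n$ gives a homomorphism $\B_n\to P^e\rtimes\mathrm{Sym}(e)$ with the same permutations as $\kappa$. Together they define a homomorphism $\B_n\to P^e\rtimes\B_e$. In the resulting geometric representation, $\Gamma$ is the stabiliser of one copy of $R$ and acts on it by $\psi$. This copy is the required piece.
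\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
Let $\Gamma=\pmcg^+(S_{h,r})$, and let $G$ be its quotient by a torsion-free normal subgroup of finite index. By a construction of Serre, $G$ acts freely on a simply connected smooth projective variety $Y$ \cite[Chapter 1]{ABCKT}. Then $M=(\T(S_{h,r})\times Y)/\Gamma$ is a smooth quasi-projective variety with fundamental group $\Gamma$. The abelianisation of $\Gamma$ is finite, so every virtually cyclic quotient of $\Gamma$ is finite. Now (1) follows from Theorem \ref{thm:dich}.

In (2), a finite image fixes a point of $\T(S)$ by Kerckhoff's theorem, and we take a constant map. Otherwise Theorem \ref{thm:dich} gives an equivariant holomorphic map $\T(S_{h,r})\times Y\to\T(S)$. It is constant along the compact factor $Y$.

For (3), let $g\ge5$ and let $\Gamma$ have finite index in $\mcg(N_{g,b})$. Every component of a multicurve has nonzero intersection with some two-sided curve, so it has infinite orbit under the powers of a Dehn twist. Moreover, $\Gamma$ contains a subgroup $\Z^2$ generated by powers of twists. Hence $\Gamma$ is non-elementary. If $\Gamma$ were quasi-projective, Theorem \ref{thm:dich} applied to the inclusion would map $\Gamma$ with finite kernel onto a Fuchsian group. This is impossible, since no Fuchsian group contains $\Z^2$.
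\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Amer. Math. Soc., 1996.

\bibitem{AAS} S. Antonakoudis, J. Aramayona, J. Souto, \emph{Holomorphic maps between moduli spaces}, Ann. Inst. Fourier 68 (2018).

\bibitem{BS} F. Benirschke, C. A. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. (2024); arXiv:2305.04153.

\bibitem{BC} J. S. Birman, D. R. J. Chillingworth, \emph{On the homeotopy group of a non-orientable surface}, Proc. Cambridge Philos. Soc. 71 (1972).

\bibitem{BLM} J. S. Birman, A. Lubotzky, J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983).

\bibitem{BT} C.-F. B\"odigheimer, U. Tillmann, \emph{Embeddings of braid groups into mapping class groups and their homology}, arXiv:1204.4310.

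\bibitem{CT} J. Carlson, D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem{Castel} F. Castel, \emph{Geometric representations of the braid groups}, Ast\'erisque 378 (2016).

\bibitem{CKO} F. Catanese, J. Keum, K. Oguiso, \emph{Some remarks on the universal cover of an open K3 surface}, Math. Ann. 325 (2003).

\bibitem{CM} L. Chen, A. Mukherjea, \emph{From braid groups to mapping class groups}, arXiv:2011.13020.

\bibitem{CS} K. Corlette, C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem{CG} M. Cornalba, P. Griffiths, \emph{Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. 28 (1975).

\bibitem{DM} G. Daskalopoulos, C. Mese, \emph{Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021), 791--916.

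\bibitem{DM2} G. Daskalopoulos, C. Mese, \emph{Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem{DW} G. Daskalopoulos, R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem{Del} T. Delzant, \emph{A finiteness property on monodromies of holomorphic families}, arXiv:1402.4384.

\bibitem{DHMS} R. De Pool, P. Huxford, D. Minahan, J. Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{GGM} D. L. Gon\c calves, J. Guaschi, M. Maldonado, \emph{Embeddings and the (virtual) cohomological dimension of the braid and mapping class groups of surfaces}, Confluentes Math. 10 (2018).

\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GL} E. A. Gorin, V. Ya. Lin, \emph{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Math. USSR Sb. 7 (1969).

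\bibitem{IS} Y. Imayoshi, H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in: Holomorphic functions and moduli II, Springer, 1988.

\bibitem{Ivanov} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem{JY} J. Jost, S.-T. Yau, \emph{Harmonic mappings and K\"ahler manifolds}, Math. Ann. 262 (1983).

\bibitem{LPT} F. Loray, J. V. Pereira, F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016).

\bibitem{MP} J. McCarthy, A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem{Sch} G. Schumacher, \emph{Harmonic maps of the moduli space of compact Riemann surfaces}, Math. Ann. 275 (1986).

\bibitem{Shiga} H. Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997).

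\bibitem{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem{SS} M. Stukow, B. Szepietowski, \emph{Geometric representations of the braid group on a nonorientable surface}, arXiv:2408.04707.

\bibitem{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{Tot} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem{Wol} S. A. Wolpert, \emph{Families of Riemann surfaces and Weil--Petersson geometry}, CBMS Regional Conf. Ser. 113, Amer. Math. Soc., 2010.

\end{thebibliography}

\end{document}
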